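# Gap Labelling for Interacting Electrons in Aperiodic Planar Insulators: Analysis of the Vortex Holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the charge density of gapped ground states of interacting particles in two-dimensional aperiodic media, in a constant magnetic field. For independent electrons this density is constrained by the gap labelling theorem. We prove that the same constraint holds for every invertible ground state, whatever the strength of the interaction. If the state has finitely many superselection sectors, the constraint holds after multiplication by an integer not exceeding their number. For quasicrystals in zero field both sets of labels are optimal. In particular, a gapped quasicrystal whose filling is not an integer combination of pattern frequencies must have a non-trivial sector. The proof rests on the phase acquired by a magnetic vortex moved around a site. We compute the mesoscopic average of this phase by a directional principal value and find that it equals the filling times the inserted flux.

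**Contents.** 1. Introduction · 2. Setting and main results · 3. Machinery: almost local observables and their dynamics · 4. Localization properties of vortex states · 5. Proof of the main results · Appendix A. A model with fractional labels · Appendix B. From line bundles to frequency modules

## 1. Introduction

A spectral gap of an aperiodic solid can be labelled by the density $\nu$ of the states below it. The works of Johnson and Moser [JM] and of Bellissard [Be] showed that $\nu$ lies in a countable group $\mathfrak F$ determined by the medium alone. For a quasicrystal, $\mathfrak F$ is generated by the frequencies of finite patterns; see [vE] for dimension two and [BKL] for dimension three. In a planar sample with magnetic flux $\phi$ per cell and Hall conductance $\sigma$, the constraint reads [DAZ, BM]

$$\sigma\in\mathbb Z,\qquad \nu-\sigma\phi\in\mathfrak F. \tag{1.1}$$

The subject remains active [ADRS, Ma, KEP]. All these results concern independent electrons, and they rest on the Fermi projection.

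We ask whether (1.1) survives interactions. This is the aperiodic form of the Lieb–Schultz–Mattis problem [LSM], and the closest results are the following.

(i) For *periodic* systems on finite tori, the filling constraint goes back to Oshikawa [Os], Hastings [Ha], and Nachtergaele and Sims [NS]. Its magnetic and fractional versions are in [LRO, BBDF1, BBDF2]. These arguments use an exact translation symmetry of the torus.

(ii) In the infinite plane, Kapustin and Sopenko [KS1] constructed flux insertions and proved that $\sigma\in\mathbb Z$ for invertible states. Bachmann, Corbelli, Fraas and Ogata [BCFO] proved that $\sigma$ is rational when there are finitely many sectors. These theorems concern $\sigma$ only.

(iii) For *quasicrystals*, filling constraints were predicted by Else, Huang, Prem and Gromov [EHPG] from effective field theory.

We know of no proof of (1.1) for general interacting systems in an aperiodic planar medium. There are two obstacles. First, the medium has no translation symmetry and does not close up on a torus. Second, $\mathfrak F$ is typically dense in $\mathbb R$, so an estimate with a small error gives no information. An exact identity is needed.

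Part of our argument parallels an idea of Marcelli, Panati and Tauber [MPT], introduced for spin transport. Their spin current is not periodic, but its change under a translation can be computed exactly, and this defect has zero average per unit volume. Using a trace that is cut off in one direction only, they then equate a quantity defined by switch functions with a density.

We consider a magnetic vortex, generated by the product of two switch functions. A translation changes the generator by a sum along a half-line. We compute this defect exactly and obtain a phase, the ***vortex holonomy***, for moving the vortex around a site.

Our first result is that the mesoscopic average of this phase equals $\theta\nu$, where $\theta$ is the inserted flux. The derivative of the phase is a sum of lattice differences, which average to zero, and a directional principal value, which produces $\nu$. That a vortex measures the charge it encircles is a familiar physical principle [HW, PV, CZ]. Here it becomes an identity for arbitrary gapped aperiodic systems.

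Our second result is the gap labelling theorem. If $q$ flux quanta form a local excitation, the vortex vectors form a line bundle over the hull of the medium, and this gives

$$q\sigma\in\mathbb Z,\qquad q(\nu-\sigma\phi)\in\mathfrak F. \tag{1.2}$$

One can take $q=1$ for invertible states. In general $q$ is at most the number of sectors. The first relation in (1.2) is essentially that of [KS1, BCFO], and the new statement is the second. We assume neither weak coupling nor a path to a non-interacting system, and $\phi$ may be irrational.

The dressed charge and the flux insertion are adapted from [Ha, BBDF1, KS1]. Section 2 states the results, Sections 3 and 4 collect the tools, and Section 5 contains the proofs. The three-dimensional problem is not treated here.

## 2. Setting and main results

Let $\mathcal A$ be the CAR algebra over $\ell^2(\mathbb Z^2)\otimes\mathbb C^N$, or the quasi-local algebra of a spin system on $\mathbb Z^2$ with $N$ states per site. In the second case the word *even* is to be ignored. We write $\mathcal A_S$ for the subalgebra of a region $S$, $|x|$ for the sup norm, $B_r(x)$ for the closed ball, and $\operatorname{Ad}u=u(\cdot)u^*$.

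The charge $n_x\in\mathcal A_{\{x\}}$ is the particle number. For spins it is the translate of a fixed self-adjoint operator with integer spectrum. For $\lambda:\mathbb Z^2\to\mathbb R$, the gauge transformation $g_\lambda$ acts on local observables as $\operatorname{Ad}\exp(i\sum_x\lambda(x)n_x)$. An observable is *neutral* if it is fixed by $g_\lambda$ for all constant $\lambda$. Neutral observables are even.

Let $\mathsf s_1,\mathsf s_2$ be the unit shifts. The magnetic translations are $\tau_1=\mathsf s_1$ and $\tau_2=\mathsf s_2\circ g_{2\pi\phi x_1}$. They satisfy

$$\tau_2\tau_1=g_{2\pi\phi}\,\tau_1\tau_2. \tag{2.1}$$

We put $\tau_x=\tau_1^{x_1}\tau_2^{x_2}$. On neutral observables this is an action of $\mathbb Z^2$.

**Definition 2.1.** For $s\in\mathbb N$ let
$$\|A\|_{s,x}=\|A\|+\sup_{r\ge0}\,(1+r)^s\operatorname{dist}(A,\mathcal A_{B_r(x)}).$$
The ***almost local*** observables are those for which all these norms are finite. They form a Fréchet algebra $\mathcal A_\infty$. An ***interaction*** is a formal sum $F=\sum_xF_x$ of neutral self-adjoint observables with $\sup_x\|F_x\|_{s,x}<\infty$ for all $s$.

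We write $[F,A]=\sum_x[F_x,A]$, and identify interactions that define the same derivation. An example is $Q_S=\sum_{x\in S}n_x$.

The medium is described by its hull. This is a compact metric space $\mathcal X$ with a minimal $\mathbb Z^2$-action $T^x=T_1^{x_1}T_2^{x_2}$ and an invariant probability measure $\mu$. Let $\mathcal C$ be the space of continuous maps from $\mathcal X$ to the neutral elements of $\mathcal A_\infty$. For $F\in\mathcal C$ we set $F_x(\xi)=\tau_x(F(T^x\xi))$.

**Assumption 2.2.** The Hamiltonian is $H_\xi=\sum_xh_x(\xi)$, where $h\in\mathcal C$ is self-adjoint and takes values in $\mathcal A_S$ for a fixed finite $S$. We are given states $\omega_\xi$, with GNS triples $(\mathcal H_\xi,\pi_\xi,\Omega_\xi)$, such that:

- (H₁) $\omega_\xi$ is pure and invariant under constant gauge transformations;
- (H₂) $\xi\mapsto\omega_\xi$ is weak\*-continuous, and $\omega_\xi\circ\tau_x=\omega_{T^x\xi}$;
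- (H₃) $\omega_\xi$ is invariant under the dynamics of $H_\xi$. The generator $\widehat H_\xi$ of this dynamics on $\mathcal H_\xi$, normalized by $\widehat H_\xi\Omega_\xi=0$, has kernel $\mathbb C\Omega_\xi$ and spectrum in $\{0\}\cup[\gamma,\infty)$, with $\gamma>0$ independent of $\xi$.

If each $H_\xi$ has a unique ground state, then (H₁) and (H₂) hold automatically. We often omit $\xi$ and $\pi_\xi$ from the notation. The ***filling*** is
$$\nu=\int_{\mathcal X}\omega_\xi(n_0)\,d\mu(\xi).$$

**Lemma 2.3 (Dressed charge).** *There are self-adjoint $k^1,k^2\in\mathcal C$ such that $\Omega_\xi$ is an eigenvector of each*
$$\tilde n_x=n_x+(k^1_x-k^1_{x+e_1})+(k^2_x-k^2_{x+e_2}). \tag{2.2}$$
*Moreover, the number*
$$\sigma=2\pi i\sum_{j,l\in\mathbb Z}\omega_\xi\big([k^1_{(p_1,j)},k^2_{(l,p_2)}]\big) \tag{2.3}$$
*is independent of $p\in\mathbb Z^2$ and of $\xi$.*

With the $k^j$ constructed in Section 5.1, formula (2.3) is the usual many-body Hall conductance in units of $e^2/h$ [BBDF1, KS1], up to the choice of orientation. We put $\widetilde Q_S=\sum_{x\in S}\tilde n_x$.

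**Definition 2.4.** A ***point excitation*** of $\omega$ is a pure state $\psi$ such that for every $l$ there are $s,C$ with
$$|\psi(A)-\omega(A)|\le C(1+|x|)^{-l}\|A\|_{s,x}\qquad(x\in\mathbb Z^2,\ A\in\mathcal A_\infty).$$
A ***sector*** is a class of point excitations with unitarily equivalent GNS representations.

The state $\omega$ is ***invertible*** if there are an even state $\omega'$ of an auxiliary system on $\mathbb Z^2$ and an automorphism $\alpha$ of the combined system with two properties:

- $\omega_\star=(\omega\otimes\omega')\circ\alpha$ is a product of even pure one-site states;
- $\sup_x\|\alpha(\varepsilon_x)\|_{s,x}<\infty$ for all $s$, where $1-\varepsilon_x$ is the support projection of $\omega_\star$ at the site $x$.

The second property holds whenever $\alpha$ is generated by an almost local time-dependent Hamiltonian. Neither charge conservation nor covariance is required of $\alpha$.

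**Definition 2.5.** The ***label group*** $\mathfrak F$ consists of the numbers $\int F\,d\mu$, where $F\in C(\mathcal X,\mathbb R)$ has the following property. There is a Hermitian line bundle over $\mathcal X$, with unitary bundle maps $U_1,U_2$ covering $T_1,T_2$, such that
$$U_1U_2=e^{2\pi iF(\xi)}U_2U_1\quad\text{on the fibre over }\xi .$$

Tensor products and duals show that $\mathfrak F$ is a group. For quasicrystals and for quasi-periodic media it is the group familiar from independent electrons [vE, BM, El], as we check in Appendix B.

**Proposition 2.6.** *(a) If $\mathcal X$ is totally disconnected, then $\mathfrak F$ is generated by the measures of the clopen sets.*

*(b) If $\mathcal X=\mathbb R^r/\mathbb Z^r$ and $T_1,T_2$ are the translations by $u,v\in\mathbb R^r$, then $\mathfrak F$ is generated by $1$, $u_i$, $v_i$ and $u_iv_j-u_jv_i$.*

We now define the vortex. Let $\Gamma_p=\{x:x_1\ge p_1,\ x_2\ge p_2\}$, whose characteristic function is a product of two switch functions. Set
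$$G_p=\sum_{x\in\Gamma_p}(n_x+k^1_x-k^1_{x+e_1}).$$
Telescoping in either direction gives
$$G_p=Q_{\Gamma_p}+\sum_{j\ge0}k^1_{p+je_2}=\widetilde Q_{\Gamma_p}-\sum_{j\ge0}k^2_{p+je_1}. \tag{2.4}$$
Let $\beta^p_\theta$ be the automorphism group generated by $i[G_p,\cdot\,]$. The ***vortex state*** with flux $\theta$ at $p$ is $\omega^p_{\xi,\theta}=\omega_\xi\circ\beta^p_\theta$. It is pure, and
$$\omega^{p+y}_{\xi,\theta}\circ\tau_y=\omega^p_{T^y\xi,\theta}. \tag{2.5}$$
Let $g^p_\theta$ be the gauge transformation by the angle $\theta$ on the half-row $R_p=\{p+je_1:j\ge0\}$.

**Lemma 2.7 (Moving the vortex).** *There are unitaries $w^1(\theta),w^2(\theta)\in\mathcal C$, equal to $1$ at $\theta=0$ and jointly continuous in $(\xi,\theta)$ together with their $\theta$-derivatives, such that*
$$\omega^p_\theta=\omega^{p+e_1}_\theta\circ\operatorname{Ad}w^1_p=\omega^{p+e_2}_\theta\circ g^p_\theta\circ\operatorname{Ad}w^2_p. \tag{2.6}$$
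*Put*
$$a=w^2_{e_1}w^1_0,\qquad b=e^{i\theta n_0}\,g^0_{-\theta}(w^1_{e_2})\,w^2_0 .$$
*There is a unique continuous real function $f$ with $f(\xi,0)=0$ and $\omega^0_{\xi,\theta}(a^*b)=e^{if(\xi,\theta)}$.*

We call $f$ the ***vortex holonomy***.

**Theorem 2.8 (Mesoscopic average of the holonomy).** *Under Assumption 2.2,*
$$\int_{\mathcal X}f(\xi,\theta)\,d\mu(\xi)=\theta\nu\qquad\text{for all }\theta\in\mathbb R .$$

**Theorem 2.9 (Gap labelling).** *Let Assumption 2.2 hold.*

1. *Suppose that $\omega_\xi$ has at most $\mathcal N<\infty$ sectors for all $\xi$ in a non-meagre set. Then there is an integer $1\le q\le\mathcal N$ such that*
$$q\sigma\in\mathbb Z,\qquad q(\nu-\sigma\phi)\in\mathfrak F .$$
2. *If $\omega_\xi$ is invertible for all $\xi$ in a non-meagre set, then $\sigma\in\mathbb Z$ and $\nu-\sigma\phi\in\mathfrak F$.*
3. *Let $\mathcal X$ be totally disconnected and $\phi=0$, and let the spin system and its Hamiltonian vary. The fillings of families of invertible states form exactly $\mathfrak F$. The fillings of families of states with finitely many sectors form exactly the rational span $\mathbb Q\mathfrak F$.*

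**Remark 2.10.**

(i) The theorem is a Lieb–Schultz–Mattis theorem for quasicrystals. For the product of two Fibonacci subshifts one has $\mathfrak F=\mathbb Z+\frac{1+\sqrt5}2\mathbb Z$. In zero field, a gapped family with $\nu=\frac12$ therefore has a non-trivial sector for generic $\xi$. One with $\nu\notin\mathbb Q(\sqrt5)$ has infinitely many.

(ii) If $\mathcal X$ is a point, then $\mathfrak F=\mathbb Z$. We obtain the Dana–Avron–Zak relation for interacting particles in the infinite plane, also at irrational flux.

(iii) Part 1 uses only that the vortex with flux $2\pi q$ lies in the sector of the ground state. We do not claim that a spectral gap alone implies the existence of such a $q$.

## 3. Machinery: almost local observables and their dynamics

We use three elementary estimates, in which $C$ depends only on $s$ and $l$:
$$\|AB\|_{s,x}\le2\|A\|_{s,x}\|B\|_{s,x},\qquad \|A\|_{s,y}\le C(1+|x-y|)^s\|A\|_{s,x},$$
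$$\|[A,B]\|_{s,y}\le C(1+|x-y|)^{-l}\|A\|_{s+l,x}\|B\|_{s+l,y}\quad(A\text{ even}). \tag{3.1}$$
They follow by approximating $A$ and $B$ in balls, which for (3.1) have radius about $|x-y|/3$. In particular, for an interaction $F$ the series $[F,A]$ converges absolutely in $\mathcal A_\infty$. This justifies the telescoping in (2.4).

The next statement is the standard consequence of Lieb–Robinson bounds. See [NSY2, KS2] for spins and [NSY1] for the fermionic bounds.

**Proposition 3.1.** *Let $F$ be an interaction. The derivation $i[F,\cdot\,]$ generates a group of automorphisms $\alpha^F_t$ preserving $\mathcal A_\infty$. For every $s$ there is $s'$ such that*
$$\|\alpha^F_tA\|_{s,x}\le C\|A\|_{s',x}.$$
*The constant is uniform in $x$, for $t$ in bounded sets, and for $F$ with bounded norms. It grows at most polynomially in $|t|$ if $F$ has finite range. The map $t\mapsto\alpha^F_tA$ is $C^1$ in $\mathcal A_\infty$, with derivative $i\alpha^F_t[F,A]=i[F,\alpha^F_tA]$.*

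**Lemma 3.2.** *Let $F,F',D$ be interactions with $F-F'=\sum_{y\in S}D_y$. For all $s,l$ there is $s'$ such that, for bounded $t$,*
$$\|\alpha^F_tA-\alpha^{F'}_tA\|_{s,x}\le C(1+\operatorname{dist}(x,S))^{-l}\|A\|_{s',x}.$$
*If the terms of $F$ depend continuously on $\xi$ with uniform bounds, then $\alpha^F_tA\in\mathcal A_\infty$ is jointly continuous in $(\xi,t,A)$.*

*Proof.* Duhamel's formula reads
$$\alpha^F_tA-\alpha^{F'}_tA=i\int_0^t\alpha^F_u\big([F-F',\alpha^{F'}_{t-u}A]\big)\,du .$$
The estimate follows from (3.1) and Proposition 3.1. Continuity follows from the same formula by dominated convergence. ∎

**Lemma 3.3.** *Let $F$ be an interaction, and let $d(\theta)\in\mathcal A_\infty$ be continuous, neutral and self-adjoint. Suppose that the states $\psi_\theta$ satisfy*
$$\partial_\theta\psi_\theta(A)=i\psi_\theta([F+d(\theta),A])\qquad(A\in\mathcal A_\infty).$$
*Then $\psi_0\circ\alpha^F_\theta=\psi_\theta\circ\operatorname{Ad}w(\theta)$ for neutral unitaries $w(\theta)\in\mathcal A_\infty$ that are $C^1$ in $\theta$ and satisfy $w(0)=1$. If $F$ and $d$ depend continuously on $\xi$ with uniform bounds, then $w$ and $\partial_\theta w$ are jointly continuous.*

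*Proof.* Let $y$ solve $\dot y=-i\alpha^F_\theta(d(\theta))\,y$ with $y(0)=1$. Its Dyson series converges in every norm $\|\cdot\|_{s,0}$, uniformly in $\xi$.

The states $\psi'_\theta=\psi_\theta\circ\alpha^F_{-\theta}$ satisfy $\partial_\theta\psi'_\theta(A)=i\psi'_\theta([\alpha^F_\theta d(\theta),A])$. Hence $\psi'_\theta(yAy^*)$ is independent of $\theta$, that is, $\psi'_\theta\circ\operatorname{Ad}y=\psi_0$. Composing with $\alpha^F_\theta$ proves the claim with $w=\alpha^F_{-\theta}(y)$. ∎

## 4. Localization properties of vortex states

In this section we use Lemma 2.3, whose proof in Section 5.1 relies only on Section 3. Estimates are uniform in $\xi$ and for bounded $\theta$.

Let $\tilde\beta^p_\theta$ be the group generated by $\widetilde Q_{\Gamma_p}$. Since $\Omega$ is an eigenvector of $\tilde n_x$, we have
$$\omega([\tilde n_x,A])=0\quad\text{for all }A,\qquad\text{and hence}\qquad\omega\circ\tilde\beta^p_\theta=\omega. \tag{4.1}$$

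**Lemma 4.1.** *Let $r_{\rm v}$ and $r_{\rm h}$ be the distances from $x$ to the rays $\{p+je_2\}_{j\ge0}$ and $\{p+je_1\}_{j\ge0}$. For all $s,l$ there is $s'$ such that*
$$\|\beta^p_\theta A-g_{\theta\chi_{\Gamma_p}}A\|_{s,x}\le C(1+r_{\rm v})^{-l}\|A\|_{s',x}, \tag{4.2}$$
$$\|\beta^p_\theta A-\tilde\beta^p_\theta A\|_{s,x}\le C(1+r_{\rm h})^{-l}\|A\|_{s',x}. \tag{4.3}$$
*For $\theta\in2\pi\mathbb Z$, the state $\omega^0_\theta$ is a point excitation of $\omega$.*

*Proof.* Apply Lemma 3.2 to the two expressions in (2.4). For $\theta\in2\pi\mathbb Z$ the gauge transformation in (4.2) is the identity. The last claim then follows from (4.1), because $\max(r_{\rm v},r_{\rm h})\ge|x|$ when $p=0$. ∎

**Lemma 4.2.** *An invertible even pure state has exactly one sector.*

*Proof.* Let $\psi$ be a point excitation of $\omega$. Since $\omega'$ is even, there is a contraction $E$ onto $\mathcal A$ with $E(AA')=A\,\omega'(A')$, and $\psi\otimes\omega'=\psi\circ E$; see [AM] for fermions. The map $E$ preserves supports, so it does not increase the norms $\|\cdot\|_{s,x}$. The state $\psi'=(\psi\otimes\omega')\circ\alpha$ therefore satisfies
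$$\sum_x\psi'(\varepsilon_x)=\sum_x(\psi-\omega)\big(E\alpha(\varepsilon_x)\big)<\infty .$$

Let $\Psi$ be the GNS vector of $\psi'$, and let $\Psi_R=\prod_{|x|>R}(1-\varepsilon_x)\Psi$. Then $\Psi_R\to\Psi$. Using matrix units on $B_R(0)$, we can write $\Psi_R$ as a finite sum of vectors $B\Phi$, where $B$ is local and $\Phi$ is annihilated by all $\varepsilon_x$. Each such $\Phi$ defines a multiple of the state $\omega_\star$. Thus $\psi'$ is normal with respect to $\omega_\star$, and $\psi\otimes\omega'$ is normal with respect to $\omega\otimes\omega'$.

The GNS representation of $\omega\otimes\omega'$, restricted to $\mathcal A$, is a multiple of that of $\omega$. So $\psi$ is normal with respect to $\omega$. Being pure, it is equivalent to $\omega$. ∎

The total charge $\widehat Q$ on $\mathcal H_\xi$ is defined by $e^{it\widehat Q}A\Omega=g_t(A)\Omega$.

**Lemma 4.3 (Charge of the vortex).** *Let $q\in\mathbb Z$, and suppose that $\omega^0_{2\pi q}$ is given by a unit vector $\Psi\in\mathcal H_\xi$. Then $\widehat Q\Psi=q\sigma\Psi$ and $q\sigma\in\mathbb Z$.*

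*Proof.* The state $\psi=\omega^0_{2\pi q}$ is invariant under $g_t$. By irreducibility, $\widehat Q\Psi=c\Psi$ for some $c$, and $c\in\mathbb Z$ because $g_{2\pi}$ is the identity.

Put $\rho_x=\omega(\tilde n_x)$. By Lemma 4.1,
$$\|(\tilde n_x-\rho_x)\Psi\|^2=(\psi-\omega)\big((\tilde n_x-\rho_x)^2\big)$$
decays faster than any power of $|x|$. Hence $\sum_x(\tilde n_x-\rho_x)\Psi$ converges. For local $A$ we have
$$\sum_x(\tilde n_x-\rho_x)A\Omega=\sum_x[\tilde n_x,A]\Omega=\sum_x[n_x,A]\Omega=\widehat QA\Omega .$$
Pairing with these vectors shows that the first sum equals $c\Psi$. Since $(\psi-\omega)(k^j_x)$ is summable in $x$, we obtain
$$c=\sum_x(\psi-\omega)(\tilde n_x)=\sum_x(\psi-\omega)(n_x)=\lim_{R\to\infty}\int_0^{2\pi q}i\,\omega^0_\theta\big([G_0,Q_{B_R(0)}]\big)\,d\theta. \tag{4.4}$$

By (2.4), $[G_0,Q_{B_R(0)}]=\sum_{j\ge0}[k^1_{(0,j)},Q_{B_R(0)}]$. By neutrality and (3.1), this differs in norm by $o(1)$ from $-C_R$, where
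$$C_R=\sum_{j\in\mathbb Z}\big[k^1_{(0,j)},Q_{\{x_2>R\}}\big].$$
For the same reasons $\|C_R\|_{s,(0,R)}$ is bounded in $R$. Hence $\omega^0_\theta(C_R)=\omega(C_R)+o(1)$, by (4.3) and (4.1). Formula (5.1) below gives $-i\omega(C_R)=\sigma/2\pi$, so (4.4) yields $c=q\sigma$. ∎

## 5. Proof of the main results

### 5.1. Proof of Lemma 2.3

Put $F^y=i[h,n_{-y}]\in\mathcal C$. Only finitely many $F^y$ are non-zero, and $\sum_yF^y=0$ because $h$ is neutral. Therefore
$$i[H,n_0]=\sum_y(F^y)_y=\sum_y\big((F^y)_y-F^y\big).$$
Telescoping along lattice paths gives self-adjoint $J^1,J^2\in\mathcal C$ with $i[H,n_x]=\sum_j(J^j_x-J^j_{x+e_j})$.

Choose a real Schwartz function $W$ with $\int W=1$ whose Fourier transform is supported in $(-\gamma,\gamma)$. Define
$$k^j=\int_{\mathbb R}W(t)\int_0^t\alpha^H_u(J^j)\,du\,dt .$$
By Proposition 3.1 and Lemma 3.2, $k^j\in\mathcal C$. With this choice (2.2) becomes $\tilde n_x=\int W(t)\alpha^H_t(n_x)\,dt$. By (H₃),
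$$\tilde n_x\Omega=\int W(t)e^{it\widehat H}\,dt\;n_x\Omega=\omega(n_x)\Omega .$$

The series (2.3) converges absolutely and uniformly by (3.1). We have $\widetilde Q_{\{x_2\ge p_2\}}=Q_{\{x_2\ge p_2\}}+\sum_lk^2_{(l,p_2)}$, so (4.1) turns (2.3) into
$$\sigma=-2\pi i\sum_{j\in\mathbb Z}\omega\big([k^1_{(p_1,j)},Q_{\{x_2\ge p_2\}}]\big). \tag{5.1}$$
Replacing $p_2$ by $p_2+1$ changes this by a multiple of the absolutely convergent series $\sum_{l,j}\omega([k^1_{(p_1,j)},n_{(l,p_2)}])$. For fixed $l$, the sum over $j$ is
$$\omega\big([\widetilde Q_{\{x_1\ge p_1\}}-Q_{\{x_1\ge p_1\}},n_{(l,p_2)}]\big)=0 .$$
So $\sigma$ does not depend on $p_2$, and by the symmetric argument it does not depend on $p_1$. It is then a continuous invariant function of $\xi$, hence constant by minimality. ∎

### 5.2. Proof of Lemma 2.7

By (2.5) it suffices to prove (2.6) for $p=0$. In both directions we apply Lemma 3.3 with $F=G_0$.

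*Direction 1.* Take $\psi_\theta=\omega^{e_1}_\theta$. It evolves with the generator
$$G_{e_1}=G_0+k^2_0-\sum_{j\ge0}\tilde n_{je_2}.$$
Put $r_j=\tilde n_{je_2}-\beta^{e_1}_{-\theta}\tilde\beta^{e_1}_\theta(\tilde n_{je_2})$. By (4.3), the series $\sum_jr_j$ converges in $\mathcal A_\infty$, uniformly in $\xi$ and for bounded $\theta$. By (4.1),
$$\psi_\theta([\tilde n_{je_2}-r_j,A])=\omega\big([\tilde\beta^{e_1}_\theta\tilde n_{je_2},\beta^{e_1}_\theta A]\big)=0 .$$
Lemma 3.3 thus applies with $d=k^2_0-\sum_{j\ge0}r_j$, and it gives $w^1$.

*Direction 2.* Take $\psi_\theta=\omega^{e_2}_\theta\circ g^0_\theta$. It evolves with the generator $g^0_{-\theta}(G_{e_2})+Q_{R_0}$. By (2.4) this equals $G_0+d$, where
$$d=-k^1_0+\sum_{j\ge1}\big(g^0_{-\theta}(k^1_{je_2})-k^1_{je_2}\big).$$
The point $je_2$ is at distance $j$ from $R_0$, so the series converges uniformly in $\mathcal A_\infty$. Lemma 3.3 gives $w^2$.

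*The holonomy.* Put $\bar e=e_1+e_2$. We use (2.6) along the two paths from $0$ to $\bar e$, together with $g^0_\theta=g^{e_1}_\theta\circ\operatorname{Ad}e^{i\theta n_0}$. This gives
$$\omega^0_\theta=\omega^{\bar e}_\theta\circ g^{e_1}_\theta\circ\operatorname{Ad}a=\omega^{\bar e}_\theta\circ g^{e_1}_\theta\circ\operatorname{Ad}b .$$
Hence the pure state $\omega^0_\theta$ is invariant under $\operatorname{Ad}(a^*b)$, and its GNS vector is an eigenvector of the unitary $a^*b$. The eigenvalue $\omega^0_\theta(a^*b)$ is jointly continuous in $(\xi,\theta)$ and equals $1$ at $\theta=0$. Lifting it along $\theta$ defines $f$. ∎

### 5.3. Proof of Theorem 2.8

We omit the subscript $\theta$ and denote $\partial_\theta$ by a dot. Let $z=a^*b$. The GNS vector of $\omega^0$ is an eigenvector of $z$ and of $z^*$, so $\omega^0([G_0,z])=0$ term by term. It follows that $\partial_\theta e^{if}=\omega^0(\dot z)$. Since $z^*\dot z=b^*\dot b-z^*(a^*\dot a)z$, we get
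$$i\dot f=\omega^0(z^*\dot z)=\omega^0(b^*\dot b)-\omega^0(a^*\dot a). \tag{5.2}$$

Define $P^j_p=-i\,\omega^p\big((w^j_p)^*\dot w^j_p\big)$. By (2.5), $P^j_p(\xi)=P^j_0(T^p\xi)$. We write (2.6) in the form
$$\omega^p\big((w^1_p)^*Aw^1_p\big)=\omega^{p+e_1}(A),\qquad\omega^p\big((w^2_p)^*Aw^2_p\big)=\omega^{p+e_2}(g^p_\theta A). \tag{5.3}$$
The first identity gives
$$-i\,\omega^0(a^*\dot a)=P^1_0+P^2_{e_1}.$$

For $b$, put $y=w^1_{e_2}$ and note that $\partial_\theta\,g^0_{-\theta}(y)=g^0_{-\theta}(\dot y-i[Q_{R_0},y])$. The second identity in (5.3) gives
$$-i\,\omega^0(b^*\dot b)=P^2_0+P^1_{e_2}+\omega^{e_2}(y^*n_0y)-\omega^{e_2}\big(y^*[Q_{R_0},y]\big).$$
By the first identity in (5.3), $\omega^{e_2}(y^*n_xy)=\omega^{\bar e}(n_x)$. Substituting in (5.2), we find
$$\dot f=(P^1_{e_2}-P^1_0)-(P^2_{e_1}-P^2_0)+\lim_{L\to\infty}\Big(\sum_{j=0}^L\omega^{e_2}(n_{je_1})-\sum_{j=1}^L\omega^{\bar e}(n_{je_1})\Big). \tag{5.4}$$
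The limit is uniform in $\xi$, by (3.1). The two sums need not converge separately; their difference is a principal value in direction 1.

We now integrate over $\mathcal X$. The terms containing $P^j$ have zero average, because $\mu$ is invariant. Put
$$M_j=\int\omega^{e_2}_\xi(n_{je_1})\,d\mu(\xi).$$
By (2.5), the average of $\omega^{\bar e}_\xi(n_{je_1})$ is $M_{j-1}$. The average of the last bracket in (5.4) therefore telescopes to $M_L$.

Gauge transformations fix $n_x$. Hence (4.2) gives $\omega^{e_2}(n_{Le_1})-\omega(n_{Le_1})\to0$ uniformly in $\xi$, so $M_L\to\nu$. Thus $\int\dot f\,d\mu=\nu$ for every $\theta$, and the theorem follows. ∎

### 5.4. Proof of Theorem 2.9

We use three standard facts about pure states of a unital C\*-algebra [KR, Chapter 10]. Equivalent pure states are conjugate by a unitary of the algebra. Pure states at norm distance less than $2$ are equivalent. In an irreducible representation, the distance between two vector states is the trace distance between the corresponding rank-one projections.

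**Part 1.**

*Step 1: choice of $q$.* Suppose that $\omega_\xi$ has at most $\mathcal N$ sectors. By Lemma 4.1, two of the states $\omega_\xi\circ\beta^0_{2\pi j}$ with $0\le j\le\mathcal N$ are equivalent. By the group law, $\omega^0_{\xi,2\pi q}$ is then equivalent to $\omega_\xi$ for some $1\le q\le\mathcal N$. One value of $q$ works on a non-meagre set.

We fix this $q$ and put $\theta=2\pi q$. Then $g^p_\theta$ is the identity, $e^{i\theta n_0}=1$, and $b=w^1_{e_2}w^2_0$.

*Step 2: uniformity over the hull.* For a unitary $V\in\mathcal A$ let
$$D_V(\xi)=\big\|\omega^0_{\xi,\theta}-\omega_\xi(V^*\cdot V)\big\| .$$
This function is lower semicontinuous, and $|D_V-D_{V'}|\le2\|V-V'\|$. For $\epsilon>0$, let $O_\epsilon$ be the open set of points having a neighbourhood on which $\sup D_V<\epsilon$ for some $V$.

Let $V$ run over a countable dense set of unitaries. By Step 1, the closed sets $\{D_V\le\epsilon/2\}$ cover a non-meagre set. One of them has non-empty interior, so $O_\epsilon\ne\emptyset$.

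By (2.5) and (2.6),
$$D_V(\xi)=D_{V'}(T_j\xi),\qquad V'=\tau_j^{-1}\big(w^j_0(\xi)V\big).$$
This relation between $V$ and $V'$ is invertible, and it is norm continuous in $\xi$. Hence $O_\epsilon$ is invariant under $T_j^{\pm1}$. By minimality, $O_\epsilon=\mathcal X$ for all $\epsilon>0$.

*Step 3: the line bundle.* By Step 2 with $\epsilon<2$, the state $\omega^0_{\xi,\theta}$ is a vector state of $\pi_\xi$ for every $\xi$. Let $\mathcal L_\xi\subset\mathcal H_\xi$ be the corresponding line and $\Pi_\xi$ the projection onto it. For $A\in\mathcal A$ put $s_A(\xi)=\Pi_\xi A\Omega_\xi$.

Where $D_V<\epsilon$, the inner product $\langle s_A(\xi),s_B(\xi)\rangle$ differs by at most $\epsilon\|A\|\|B\|$ from the continuous function $\omega_\xi(A^*V)\,\omega_\xi(V^*B)$. By Step 2, all these inner products are therefore continuous. At each point some $s_A$ is non-zero. So the sections $s_A$ make $\mathcal L=(\mathcal L_\xi)$ a Hermitian line bundle over $\mathcal X$.

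By (H₂), the formula $S_jA\Omega_\xi=\tau_j^{-1}(A)\Omega_{T_j\xi}$ defines a unitary $S_j:\mathcal H_\xi\to\mathcal H_{T_j\xi}$. By (2.5) and (2.6), the unitary $U_j=S_j\,\pi_\xi(w^j_0(\xi))$ maps $\mathcal L_\xi$ onto $\mathcal L_{T_j\xi}$. It is a continuous bundle map, because
$$U_js_A(\xi)=s_{A'}(T_j\xi),\qquad A'=\tau_j^{-1}\big(w^j_0(\xi)A\big),$$
and $A'$ is norm continuous in $\xi$.

*Step 4: the commutator.* Moving $S_1$ and $S_2$ to the left gives
$$U_2U_1=S_2S_1\,\pi_\xi(a),\qquad U_1U_2=S_1S_2\,\pi_\xi(b).$$
By (2.1), $S_1S_2=S_2S_1e^{-2\pi i\phi\widehat Q}$. On $\mathcal L_\xi$ we have $\pi_\xi(b)=e^{if(\xi,2\pi q)}\pi_\xi(a)$ by Lemma 2.7, and $\widehat Q=q\sigma\in\mathbb Z$ by Lemma 4.3. Since $a$ and $b$ are neutral, it follows that $U_1U_2=e^{2\pi iF}U_2U_1$ on $\mathcal L$, where
$$F(\xi)=\frac{f(\xi,2\pi q)}{2\pi}-q\sigma\phi .$$
By Theorem 2.8, $\int F\,d\mu=q(\nu-\sigma\phi)$. This number belongs to $\mathfrak F$ by Definition 2.5.

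**Part 2.** By Lemma 4.2, Part 1 applies with $\mathcal N=1$.

**Part 3.** If every $\omega_\xi$ has finitely many sectors, their number is bounded on a non-meagre set, by Baire's theorem. Parts 1 and 2 then show that the fillings lie in $\mathbb Q\mathfrak F$ and $\mathfrak F$, respectively.

Conversely, by Proposition 2.6(a) every element of $\mathfrak F$ equals $\int\chi\,d\mu$ for some $\chi\in C(\mathcal X,\mathbb Z)$. For each $q\ge1$, Appendix A gives a family with filling $q^{-1}\int\chi\,d\mu$ and at most $q^2$ sectors. For $q=1$ it consists of product states. ∎

## Appendix A. A model with fractional labels

The model is Kitaev's $\mathbb Z_q$ toric code [Ki] with a background pattern, made charge conserving in the spirit of [LBKS].

**A.1. The Hamiltonian.** Attach to each site $x$ the two edges $(x,j)$, $j=1,2$, each carrying a variable $\ell_{x,j}\in\{0,\dots,q-1\}$. The site also carries a charge register $n_x\in\{-K,\dots,K\}$. Put
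$$m_x=\chi(T^x\xi)+\sum_{j=1,2}(\ell_{x,j}-\ell_{x-e_j,j}),$$
and choose $K$ so large that always $|m_x|\le qK$. We use three families of commuting projections:

- $A_x$ projects onto $m_x\equiv0\pmod q$;
- $Z_x$ projects onto $n_x=0$;
- $B_P$ projects onto the vectors invariant under adding the oriented boundary of the plaquette $P$ to $\ell$, modulo $q$.

Let $\kappa$ be the finite-range automorphism implemented by the commuting controlled shifts $n_x\mapsto n_x+\lfloor m_x/q\rfloor$ modulo $2K+1$. Set
$$H_\xi=\sum_x\big(1-\kappa(A_xZ_x)\big)+\sum_P\Big(1-\kappa\Big(B_P\prod_{x\in P}A_xZ_x\Big)\Big).$$
The projection $\kappa(A_xZ_x)$ imposes $qn_x=m_x$. A plaquette term preserves this constraint at the four corners of $P$, and it does not change $\sum_{x\in P}m_x$. All terms are therefore neutral.

**A.2. The ground state.** Undo $\kappa$. Consider a finite product of clock and shift operators on the edges. Either it fails to commute with some vertex or plaquette stabilizer, or it is proportional to a finite product of stabilizers, since the plane is contractible. Finitely many stabilizers are always independent. Hence each assignment of eigenvalues to all stabilizers and registers is realized by exactly one state, which is pure.

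In particular there is a unique state $\omega_\xi$ in which every term of $H_\xi$ vanishes. Uniqueness gives (H₁) and (H₂). Its GNS space is spanned by joint eigenvectors of the stabilizers and registers, and those violating no constraint are multiples of $\Omega_\xi$. This gives (H₃) with $\gamma=1$.

Each edge variable is uniformly distributed in $\omega_\xi$. Hence $\omega_\xi(n_x)=\chi(T^x\xi)/q$, and $\nu=q^{-1}\int\chi\,d\mu$.

**A.3. The sectors.** In a point excitation, the probabilities of violating the constraints are summable. As in Lemma 4.2, its GNS space therefore contains a joint eigenvector that violates only finitely many of them. Finite strings of clock and shift operators move all violations to one fixed vertex and one fixed plaquette, and on-site shifts reset the registers. The resulting vector state is determined by two elements of $\mathbb Z_q$. The representation is irreducible, so there are at most $q^2$ sectors.

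## Appendix B. From line bundles to frequency modules

*Proof of Proposition 2.6.* Let $U^0_1,U^0_2$ be reference lifts of $T_1,T_2$ on a line bundle, with commutator $e^{2\pi iF^0}$. Any other lifts have the form $U_j=\lambda_j(\xi)U^0_j$ with $\lambda_j\in C(\mathcal X,U(1))$. Their commutator is
$$e^{2\pi iF}=e^{2\pi iF^0}\,\frac{\lambda_1\circ T_2}{\lambda_1}\,\frac{\lambda_2}{\lambda_2\circ T_1}. \tag{B.1}$$

(a) On a totally disconnected space every line bundle is trivial, so we may take $F^0=0$. Also $\lambda_j=e^{2\pi i\varphi_j}$ with $\varphi_j$ real and continuous. By (B.1),
$$F-(\varphi_1\circ T_2-\varphi_1)+(\varphi_2\circ T_1-\varphi_2)$$
is a continuous integer-valued function, and it has the same average as $F$. Conversely, every $F\in C(\mathcal X,\mathbb Z)$ is admissible for the trivial lifts.

(b) Every Hermitian line bundle on the torus is isomorphic to one with a connection of constant curvature $2\pi B$, where $B$ is an integer antisymmetric matrix. Parallel transport along $u$ and $v$ gives reference lifts with $F^0=\pm B(u,v)$.

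Write $\lambda_j=\exp 2\pi i(c_j\cdot\xi+\varphi_j(\xi))$, with $c_j\in\mathbb Z^r$ and $\varphi_j$ real and continuous. Since the torus is connected, (B.1) gives
$$\int F\,d\mu\in\pm B(u,v)+c_1\cdot v-c_2\cdot u+\mathbb Z .$$
All choices of $B$, $c_1$, $c_2$ and of the integer occur. ∎
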